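# On the nonvanishing of triple product L-functions

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $f$, $g$, $h$ be holomorphic newforms of squarefree level $N$ and trivial character. By a theorem of Harris and Kudla [HK2], conjectured by Jacquet, the central value $L(\frac12,f\otimes g\otimes h)$ is nonzero exactly when there is a quaternion algebra $B'$ on which some trilinear period
$$\int_{\mathbb A^\times B'^\times\backslash B'^\times(\mathbb A)} f'(b)\,g'(b)\,h'(b)\,d^\times b \tag{0.1}$$
of vectors in the three associated representations is nonzero. This criterion does not tell us how often the value vanishes. One expects vanishing to be exceptional when the root number is $+1$. In this paper we prove a strong form of this expectation as the weights vary.

For $i=1,2,3$, fix signs $\eta_{i,\ell}$ for $\ell\mid N$. Let $\mathcal F_i$ be the set of newforms of level $N$, of any even weight $k\ge4$, with $a_\ell=\eta_{i,\ell}\ell^{k/2-1}$. The number of those of weight $k$ is asymptotic to a positive multiple of $k$. Let $D$ be the product of the primes $\ell\mid N$ with $\eta_{1,\ell}\eta_{2,\ell}\eta_{3,\ell}=1$. These are the primes at which the local root number of the triple product is $-1$ [Pr]. When $k_f\ge k_g+k_h$, the global root number is $+1$ if and only if $D$ has an even number of prime factors.

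Call a subset of $\mathcal F_i$ *sparse* if the number of its elements of weight $k$ is bounded independently of $k$. By *almost all* we always mean all outside a sparse set.

**Theorem.** *Suppose that $D>1$ has an even number of prime factors. Then, for almost all $h\in\mathcal F_3$, the following holds for almost all $g\in\mathcal F_2$: there is a constant $C(g,h)$ such that, for every $k$,*
$$\#\{f\in\mathcal F_1 \text{ of weight } k\ \mid\ L(\tfrac12,f\otimes g\otimes h)=0\}\le C(g,h). \tag{0.2}$$

In particular, the proportion of nonzero central values tends to $1$ when $k_f$, $k_g$ and $k_h$ tend to infinity in this order.

**Corollary.** *There are constants $c$, $c(h)$ and $c(g,h)$ such that $L(\frac12,f\otimes g\otimes h)\neq0$ whenever the Hecke fields of $h$, $g$ and $f$ have degrees greater than $c$, $c(h)$ and $c(g,h)$ respectively.*

We do not treat the case $D=1$, and we do not show that (0.2) holds for every pair $(g,h)$. Our constants are ineffective.

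Earlier results on this question come from averages of central values. In weight $2$ and prime level $N$, Feigon and Whitehouse [FW] showed that, for each $h$, at least $N^{3/4-\epsilon}$ of the roughly $N^2$ pairs $(f,g)$ give a nonzero value. Guan [Gu] extended their method to higher weights. For comparison, in degree two the mollifier method of Iwaniec and Sarnak [IS] reaches one half of the values with root number $+1$.

Our method uses no moments. We uniformize the Shimura curve of discriminant $D$ at a prime $p\mid D$. The periods (0.1), for fixed $g$ and $h$, then become the values of a single distribution invariant under the $p$-adic geodesic flow (§3). It is an analogue of the Patterson–Sullivan distributions of Anantharaman and Zelditch [AZ]. The invariant measures of each parity turn out to have rank one over the big Hecke algebra. As a result, the vanishing of the periods is governed by two rigid analytic functions on a surface (§2). The difficulty is to show that these functions are nonzero on every irreducible component. We reduce this to a statement about products of automorphic forms (§4), which is proved in the Appendix by a positivity argument.

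The splitting into two pieces of rank one is an automorphic counterpart of the local sign decomposition of Burungale, Kobayashi, Nakamura and Ota [BKNO], although we do not use their theorem. Other $p$-adic L-functions on full deformation spaces were constructed by Loeffler [Lo].

## §1. $p$-adic automorphic forms

Fix an odd prime $p\mid D$, an isomorphism $\mathbb C_p\simeq\mathbb C$, and a finite extension $E$ of $\mathbb Q_p$ with ring of integers $\mathcal O$. We enlarge $E$ whenever it is convenient.

Let $B$ be the definite quaternion algebra of discriminant $D/p$. Put $\mathbf G=B^\times/\mathbb G_m$ and $G=\mathbf G(\mathbb Q_p)=PGL_2(\mathbb Q_p)$. Let $U\subset\mathbf G(\mathbb A_f^p)$ be the image of the normalizer of an Eichler order of level $N/D$. Then $\Gamma=\mathbf G(\mathbb Q)\cap U$ is a cocompact lattice in $G$. Writing $v_\ell$ for the valuation of the reduced norm, define characters of $\Gamma$ by
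$$\chi_i=\prod_{\ell\mid D}\eta_{i,\ell}^{\,v_\ell}\prod_{\ell\mid N/D}(-\eta_{i,\ell})^{v_\ell}. \tag{1.1}$$
The same formula without the factor at $p$ defines a character $\chi_i$ of $U$. Note that $\chi_1=\chi_2\chi_3$.

Let $\mathcal C_i$ be the Banach space of continuous functions $\varphi:G\to E$ with $\varphi(\gamma x)=\chi_i(\gamma)\varphi(x)$ for $\gamma\in\Gamma$. Multiplication maps $\mathcal C_2\times\mathcal C_3$ to $\mathcal C_1$. After twisting by $\eta_{i,p}^{v_p}$, the elements of $\mathcal C_i$ are the continuous functions on $\mathbf G(\mathbb Q)\backslash\mathbf G(\mathbb A_f)$ which transform under $U$ by $\chi_i$. We omit the index $i$ in §§1 and 2.

Let $M$ be the $\mathcal O$-dual of the unit ball of $\mathcal C$, with its compact weak topology. It is free of finite rank over $\mathcal O[[K]]$, where $K$ is a small principal congruence subgroup of $PGL_2(\mathbb Z_p)$. Let $\mathbb T$ be the closed subalgebra of $\mathrm{End}_K(M)$ generated by the $T_\ell$ for $\ell\nmid N$. It is a reduced, $\mathcal O$-flat, finite product of complete noetherian local rings.

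By a *point* we mean a closed point $x$ of $\mathrm{Spec}\,\mathbb T[1/p]$. It has a residue field $k(x)$, an eigenspace $\mathcal C[x]$, and a two-dimensional Galois representation $\rho_x$. We call $x$ *nonordinary* if $\rho_x|_{G_{\mathbb Q_p}}$ is absolutely irreducible. In that case $\Pi_x$ denotes the Banach representation of $G$ attached to it by the $p$-adic local Langlands correspondence.

We recall what is needed from that theory. Let $\mathfrak M$ be the category of compact $\mathbb T[G]$-subquotients of finite powers of $M$.

**Proposition 1.1.** *(i) There is an exact, faithful, $\mathbb T$-linear functor $\mathbf V$ from $\mathfrak M$ to finitely generated $\mathbb T$-modules. An object killed by the radical of $\mathbb T$ is dual to a smooth representation of finite length.*

*(ii) If $x$ is nonordinary and $M'\in\mathfrak M$, then $M'\otimes_{\mathbb T}k(x)$ is a finite direct sum of copies of $\Pi_x^*$.*

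*Proof.* Take $\mathbf V=\mathrm{Hom}(\mathbf P,\cdot)$, where $\mathbf P$ is the sum of the projective generators of the relevant blocks. The local pseudodeformation rings act on $M$ through the centres of the blocks, and also through $\mathbb T$. The two actions agree, by [Pan, §3] and [PT, §7]. Both assertions then follow from the description of the blocks in [Pa] and [PT]. ∎

Let $V_j$ be the space of sections $Q(z)\,dz^{1-j}$ on $\mathbb P^1$, where $\deg Q\le 2j-2$. Let $\mathrm{St}$ be the space of locally constant functions on $\mathbb P^1(\mathbb Q_p)$ modulo constants. The locally algebraic vectors of $\mathcal C$ are the classical automorphic forms, and $\mathbb T$ acts semisimply on them.

By the Jacquet–Langlands correspondence, a form $f\in\mathcal F$ of weight $2j$ gives a point $x_f$. The locally algebraic vectors of $\mathcal C[x_f]$ are the image of an embedding
$$\iota_f:\mathrm{St}\otimes V_j\longrightarrow\mathcal C. \tag{1.2}$$
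The point $x_f$ is nonordinary, since $f$ is Steinberg at $p$ and has weight greater than $2$. By Proposition 1.1 (ii), $\Pi_f:=\mathcal C[x_f]$ is irreducible.

Let $A\subset G$ be the diagonal torus. Let $\gamma_0$ be a topological generator of its maximal compact subgroup $A_0$, and let $\lambda=\mathrm{diag}(p,1)$. The homology of $A$ is computed by the Koszul complex of $\gamma_0-1$ and $\lambda-1$.

**Proposition 1.2.** *(i) If $\pi$ is an irreducible admissible mod $p$ representation of $G$, then $H_*(A,\pi^\vee)$ is finite.*

*(ii) If $x$ is nonordinary, then $\Pi_x$ is topologically irreducible under the Borel subgroup. Moreover $H_0(A,\Pi_x^*)=0$ and $\dim H_1(A,\Pi_x^*)=2$. Every linear form on the last space is given by a cocycle with locally analytic values in $\Pi_x$.*

*Proof.* We use Colmez's description of these representations, [Co], [CD]. As a representation of the mirabolic subgroup, $\Pi_x^*$ is $(\varprojlim_\psi\mathbf D^\natural)[1/p]$. Here $\mathbf D$ is the $(\varphi,\Gamma)$-module of a lattice in a twist $W$ of $\rho_x|_{G_{\mathbb Q_p}}$, and this representation is irreducible. The same description holds for $\pi^\vee$, with a torsion module $\mathbf D$, up to a finite kernel and cokernel.

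The projection to $\mathbf D^\natural$ takes $\lambda^{-1}$ to $\psi$, and $\lambda-1$ is bijective on its kernel. Also $\psi-1$ is bijective on $\mathbf D/\mathbf D^\sharp$, and $\mathbf D^\sharp/\mathbf D^\natural$ is finite. Up to finite groups, therefore, the Koszul complex is quasi-isomorphic to Herr's complex. This gives (i). It also gives $H_i(A,\Pi_x^*)=H^{2-i}(\mathbb Q_p,W)$, from which the dimensions follow.

By Tate duality, a linear form on $H^1(\mathbb Q_p,W)$ is given by a cocycle in the dual module $\check{\mathbf D}$. This cocycle can be taken overconvergent [Li]. The transpose of the projection is the natural map $\check{\mathbf D}\to\Pi_x$, which takes overconvergent elements to locally analytic vectors, [Co, Ch. V], [CD]. ∎

We may assume that the irreducible components of $\mathrm{Spec}\,\mathbb T$ remain irreducible when $E$ is enlarged. The rigid generic fibre $Z^{\rm rig}$ of each component $Z$ is irreducible [Cn, §2.3].

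**Lemma 1.3.** *Let $\Theta$ be a nonzero analytic function on $Z^{\rm rig}$. Then the set of $f\in\mathcal F$ with $x_f\in Z$ and $\Theta(x_f)=0$ is sparse. In particular, a set which is not sparse is Zariski dense in some component.*

*Proof.* The algebra $\mathbb T$ acts by matrices over $\mathcal O[[K]]$, and $K$ acts trivially mod $p$ on a lattice in each $V_j$. Let $J\subset\mathbb T$ be the open ideal of elements whose matrices have augmentation divisible by $p$. Considering the action on $\mathrm{Hom}_K(V_j,\mathcal C)$, we find that $|t(x_f)|\le|p|$ for all $t\in J$ and all $f$. Thus all the $x_f$ lie in one affinoid.

Next, the tangent space at $x_f$ embeds in $H^1(\mathbb Z[1/N],\mathrm{ad}^0\rho_f)$. The Bloch–Kato subgroup of this group vanishes [NT]. The local quotients $H^1/H^1_f$ are zero at $\ell\ne p$ and have dimension $2$ at $p$. Hence $\dim Z^{\rm rig}\le2$ if $Z$ contains some $x_f$.

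The points in question therefore lie on finitely many irreducible affinoids of dimension at most $1$. On a finite cover of each of these, the $\rho_x$ form a family. By Sen's theorem [Se], $(k_f-1)^2$ is then the value at $x_f$ of an analytic function. If this function is constant, only finitely many $f$ occur. Otherwise its fibres have bounded cardinality. ∎

Let $\mathfrak p$ be the minimal prime of $Z$. The kernel of $M\to M_{\mathfrak p}$ is finitely generated over $\mathcal O[[K]]$, so it is killed by a single element $t_Z\notin\mathfrak p$. Since $\mathbb T$ is reduced, $t_Z\mathfrak p=0$. Hence $t_Z$ vanishes at every point outside $Z$.

**Lemma 1.4.** *Suppose that a continuous linear form on $\mathcal C$ vanishes on $\Pi_f$ for a set of $f$ which is Zariski dense in $Z$. Then it vanishes on $t_Z\mathcal C$.*

*Proof.* Let $M'\subset M$ be the annihilator of these $\Pi_f$. The submodule $\mathbf V(M')$ of $\mathbf V(M)$ has zero image in a dense set of fibres over $Z$. So it is killed by some $\tau\notin\mathfrak p$. Since $\mathbf V$ is exact and faithful, $\tau M'=0$, and hence $t_ZM'=0$. ∎

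Call $Z$ *essential* if the $x_f$ lying on it are Zariski dense in it. In that case, Lemma 1.4 shows that $t_Z\mathcal C$ is *new*. By this we mean that it is killed by the traces to maximal level at each $\ell\mid N/D$.

## §2. Invariant distributions for the geodesic flow

For an oriented edge $e$ of the tree of $G$, let $\bar e$ be the opposite edge. Let $I_e\subset\mathbb P^1(\mathbb Q_p)$ be the set of ends towards which $e$ points. Then
$$G/A=\{(a,b)\mid a\ne b\},\qquad G/A_0=\{(a,b,e)\mid a\in I_e,\ b\in I_{\bar e}\}. \tag{2.1}$$
Acting on the right, $\lambda$ moves $e$ one step towards $a$, and the Weyl element $w$ sends $(a,b,e)$ to $(b,a,\bar e)$.

Let $\mathcal N$ be the module of $\lambda$-invariant linear forms of norm at most $1$ on $\mathcal C^{A_0}$. Since $M$ is projective over $\mathcal O[[A_0]]$, we have $\mathcal N=H_1(A,M)$. The involution $w$ commutes with $\mathbb T$ and gives a decomposition $\mathcal N=\mathcal N^+\oplus\mathcal N^-$.

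**Proposition 2.1.** *(i) The $\mathbb T$-module $\mathcal N$ is finitely generated, and has rank at most $2$ on every essential component.*

*(ii) If $x$ is nonordinary, every linear form on $\mathcal N\otimes k(x)$ is of the form $n\mapsto n(\varphi)$, for some locally analytic $\varphi\in\mathcal C^{A_0}\otimes k(x)$.*

*Proof.* We first show that $H_*(A,M')$ is finitely generated for every $M'\in\mathfrak M$. Fix generators of the radical of $\mathbb T$, and use induction on the number of them which do not kill $M'$. If there are none, apply Propositions 1.1 (i) and 1.2 (i). If $t$ is one of them, the induction hypothesis applies to the kernel and cokernel of $t$ on $M'$. It follows that $H_*(A,M')/t$ is finitely generated, and Nakayama's lemma for compact modules finishes the induction.

Let $x$ be nonordinary, with prime ideal $\mathfrak q=(t_1,\dots,t_d)$. Let $M'$ be the kernel of the resulting surjection $M^d\to\mathfrak qM$. By Propositions 1.1 (ii) and 1.2 (ii), $H_0(A,M')$ vanishes after localization at $x$. So, at $x$, the image of $H_1(A,\mathfrak qM)$ in $\mathcal N$ is $\mathfrak q\mathcal N$. This gives an injection
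$$\mathcal N\otimes k(x)\hookrightarrow H_1(A,\mathcal C[x]^*). \tag{2.2}$$
For $x=x_f$ the target has dimension $2$, which proves (i).

By (2.2), a linear form as in (ii) is given by a cocycle with locally analytic values in $\mathcal C[x]$. After averaging over the torsion subgroup of $A_0$, we may assume that its values are invariant under that subgroup. The group $1+p\mathbb Z_p$ acts freely on $\Gamma\backslash G$, so the value at $\gamma_0$ is $(\gamma_0-1)y$ for a locally analytic $y\in\mathcal C\otimes k(x)$. Subtract the coboundary of $y$. The value of the new cocycle at $\lambda$ is then, up to sign, the required $\varphi$. ∎

The distributions that we shall need are not bounded, so we approximate them by elements of $\mathcal N[1/p]$.

Fix a torsion-free normal subgroup $\Gamma'\subset\Gamma$ of finite index on which the $\chi_i$ are trivial. Put $Y=\Gamma'\backslash G/A_0$. Using elements of $G$ to identify the $I_e$ with $\mathbb Z_p$, we write $Y$ as a finite union of copies of $\mathbb Z_p\times\mathbb Z_p$. In these coordinates $\lambda$ acts locally by a Möbius transformation in each variable. It expands $a$ and contracts $b$, both by a factor $p$.

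Let $\|\varphi\|_r$ be the maximum of the Gauss norms of $\varphi$ on the products of discs of radius $p^{-r}$. We use the same notation for the dual norm. By Amice's theorem, $\|\varphi\|_r\le1$ if and only if each Mahler coefficient $c_{ij}$ of $\varphi$ is divisible by $\lfloor i/p^r\rfloor!\,\lfloor j/p^r\rfloor!$. A distribution $P$ on $Y$ is *tempered* if $\|P\|_r=O(p^{dr})$ for some $d$.

The next lemma is a $p$-adic version of Livšic's theorem [Lv].

**Lemma 2.2.** *Let $1\le m\le\infty$, and put $p^\infty=0$. Suppose that $\|\varphi\|_r\le1$ and that the sum of $\varphi$ over every periodic orbit of $\lambda$ in $Y$ is divisible by $p^m$. Then there is a function $\psi$ with $\|\psi\|_{r+1}\le1$ such that, pointwise,*
$$\varphi\equiv\psi\circ\lambda-\psi \pmod{p^m}. \tag{2.3}$$

*Proof.* Suppose first that $m<\infty$. Then $\varphi$ mod $p^m$ is a function on the edges of a finite directed graph, whose vertices are the non-backtracking paths of a suitable length in the quotient of the tree by $\Gamma'$. This graph is strongly connected, and the sums of $\varphi$ over its cycles vanish. So (2.3) has a locally constant solution $\bar\psi:Y\to\mathcal O/p^m$, unique up to a constant.

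If $y=(a,b,e)$ and $y'=(a,b',e)$, then
$$\bar\psi(y')-\bar\psi(y)=\sum_{n\ge0}\big(\varphi(y\lambda^n)-\varphi(y'\lambda^n)\big).$$
Since $\lambda$ contracts $b$, the function $b\mapsto\bar\psi(a,b,e)$ is the reduction of a function with $\|\cdot\|_r\le1$. Using $\lambda^{-1}$, we get the same statement in the variable $a$. Thus the Mahler coefficient $c_{ij}$ of $\bar\psi$ is divisible by $\lfloor i/p^r\rfloor!$, and also by $\lfloor j/p^r\rfloor!$. Since $v(n!)\ge2v(\lfloor n/p\rfloor!)$, it is divisible by $\lfloor i/p^{r+1}\rfloor!\,\lfloor j/p^{r+1}\rfloor!$. Lifting the coefficients gives $\psi$.

For $m=\infty$, normalize the functions $\bar\psi$ at a base point and pass to the limit. ∎

**Lemma 2.3.** *Let $P$ be a tempered $\lambda$-invariant distribution, and fix $r$. Then there are $n_m\in\mathcal N[1/p]$ such that, as linear forms on the locally analytic vectors of $\mathcal C^{A_0}$,*
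$$\|n_m\|=O(m^d),\qquad \|P-n_m\|_r=O(m^dp^{-m}). \tag{2.4}$$

*Proof.* Let $\mathcal L\subset\mathcal C^{A_0}$ be the unit ball for $\|\cdot\|_r$. Suppose that $\varphi\in\mathcal L$ and that $n(\varphi)\in p^m\mathcal O$ for all $n\in\mathcal N$. Sums over periodic orbits belong to $\mathcal N$, so Lemma 2.2 applies.

The function $\varphi'=\varphi-\psi\circ\lambda+\psi$ has values in $p^m\mathcal O$ and satisfies $\|\varphi'\|_{r+2}\le1$. Its Mahler coefficients therefore have valuation at least $\max(m,\,c(i+j)-c')$, where $c>0$ and $c'$ depend only on $r$. The values of $P$ on the Mahler basis are $O((1+i+j)^d)$. Hence $P(\varphi)=P(\varphi')=O(m^dp^{-m})$.

We can thus choose $\delta_m\in\mathcal O$, with $|\delta_m|^{-1}=O(m^d)$, such that $\delta_mP$ defines an element of $\mathrm{Hom}(\mathcal L,\mathcal O/p^m)$ which kills every such $\varphi$. The image of the compact module $\mathcal N$ in this group is closed. By Pontryagin duality, it contains $\delta_mP$. Dividing a preimage by $\delta_m$ gives $n_m$. ∎

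The following argument, of Hartogs type, turns the pointwise statement of Proposition 2.1 (ii) into a uniform one.

**Lemma 2.4.** *Let $Z=\mathrm{Spec}\,\mathbb T/\mathfrak p$ be essential, and let $\theta:\mathcal N\to\mathbb T/\mathfrak p$ be $\mathbb T$-linear. There is an $r$ with the following property. For each affinoid $\mathcal U\subset Z^{\rm rig}$, there are $C$ and $0<\alpha<1$ such that*
$$\sup_{\mathcal U}|\theta(n)|\le C\,\|n\|^{1-\alpha}\,\|n\|_r^{\alpha}\qquad\text{for all } n\in\mathcal N[1/p]. \tag{2.5}$$

*Proof.* By scaling, it suffices to bound the left side by $C\|n\|_r^\alpha$ for $n\in\mathcal N$. The ring $\mathbb T/\mathfrak p$ is finite over a power series subring $S=\mathcal O[[u_1,\dots,u_s]]$. Let $F_{n,i}\in S$ be the nonleading coefficients of the characteristic polynomial of $\theta(n)$. It is enough to bound these in the same way on every polydisc of radius $\rho<1$.

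The nonordinary points form a dense open subset of $Z[1/p]$. So, for $y\in(p\mathbb Z_p)^s$ outside the zero set of a nonzero element of $S$, all points above $y$ are nonordinary. By Proposition 2.1 (ii), each such $y$ lies in one of the closed sets
$$\{y\ \mid\ |F_{n,i}(y)|\le r\|n\|_r\ \text{ for all } n\in\mathcal N \text{ and all } i\},\qquad r=1,2,\dots.$$
By Baire's theorem, one of these sets contains a box $y+p^c\mathbb Z_p^s$, with $c\ge2$. This fixes $r$.

Now suppose that $F\in S$ has valuation at least $m$ on the box, and write $F(y+u)=\sum a_\nu u^\nu$. The terms with $|\nu|\ge m/c$ have valuation at least $m$ there. The remaining terms form a polynomial in $u/p^c$ of degree less than $m/c$. Its Mahler expansion shows that its coefficients have valuation at least $m/2$. Hence $v(a_\nu)\ge m/4$ for $|\nu|\le m/4c$. For $\rho\ge|p|$, it follows that $|F|\le\max(p^{-m/4},\rho^{m/4c})$ on the polydisc of radius $\rho$. This is the required bound. ∎

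Let $Z$ be essential, and suppose that $\mathcal N^\epsilon$ has rank at most $1$ on $Z$, where $\epsilon=\pm$. Choose $\tau^\epsilon\notin\mathfrak p$ and $n^\epsilon\in\mathcal N^\epsilon$ with
$$\tau^\epsilon\mathcal N^\epsilon\subset\mathbb T\,n^\epsilon. \tag{2.6}$$
If the rank is $0$, we take $n^\epsilon=0$.

**Proposition 2.5.** *In this situation, let $P$ be a tempered $\lambda$-invariant distribution with $P\circ w=\epsilon P$. Then there is an analytic function $\Theta$ on $Z^{\rm rig}$ such that*
$$\tau^\epsilon(x)\,P(\varphi)=\Theta(x)\,n^\epsilon(\varphi) \tag{2.7}$$
*for every point $x$ of $Z$ and every locally analytic $\varphi\in\mathcal C[x]^{A_0}$. If the rank is $0$, we may take $\Theta=0$.*

*Proof.* In rank $1$, the relation $\tau^\epsilon n=\theta(n)n^\epsilon$ defines a $\mathbb T$-linear map $\theta:\mathcal N^\epsilon\to\mathbb T/\mathfrak p$. In rank $0$, put $\theta=0$.

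Take $r$ as in Lemma 2.4 and $n_m\in\mathcal N^\epsilon[1/p]$ as in Lemma 2.3. By (2.4) and (2.5), the $\theta(n_m)$ converge uniformly on each affinoid to an analytic function $\Theta$. The same estimates show that $\Theta$ does not change if we use a sequence $n_m$ constructed for a larger $r$. Given $\varphi$, choose $r$ with $\|\varphi\|_r<\infty$, and pass to the limit in
$$\tau^\epsilon(x)\,n_m(\varphi)=\theta(n_m)(x)\,n^\epsilon(\varphi).\qquad∎$$

## §3. Rankin–Cohen brackets on the Shimura curve

Let $g\in\mathcal F_2$ and $h\in\mathcal F_3$ have weights $2s>2s'$, and put $d=s-s'$. Let $\omega$ be the canonical bundle of $\mathbb P^1$.

Define $\mu_g$ by $\iota_g(u)(x)=\mu_g(xu)$. By Teitelbaum's theorem [Te], $\mu_g$ extends to a tempered linear form on the locally analytic sections of $\omega^{1-s}$ over $\mathbb P^1(\mathbb Q_p)$, and it kills $V_s$. Moreover
$$g(z)=\int\frac{d\mu_g(a)}{z-a} \tag{3.1}$$
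is a nonzero rigid analytic modular form of weight $2s$ on the Drinfeld upper half plane, with the Hecke eigenvalues of $g$. The same holds for $h$.

On $G/A$, the form $da\,db/(a-b)^2$ is $G$-invariant. For fixed $a$, the function $y=1/(b-a)$ is an affine coordinate on $\mathbb P^1-\{a\}$. Hence
$$\Delta u=(a-b)^{2s'-2}\,\partial_y^{\,d}u\cdot da^{1-s}\,db^{1-s'} \tag{3.2}$$
is a $G$-equivariant differential operator from functions to sections of $\omega^{1-s}\boxtimes\omega^{1-s'}$. Thus $\mu=(\mu_g\otimes\mu_h)\circ\Delta$ is a distribution on $G/A$ which transforms under $\Gamma$ by $\chi_1$. It defines a tempered $\lambda$-invariant distribution on $Y$ by
$$P_{g,h}(\varphi)=\sum_{e \bmod \Gamma'}\mu\big(1_{I_e\times I_{\bar e}}\cdot\varphi(\cdot,\cdot,e)\big). \tag{3.3}$$
Put $P^\epsilon_{g,h}=P_{g,h}+\epsilon P_{g,h}\circ w$.

Let $q=\frac1{z-a}-\frac1{z-b}$. For $Q\in V_j$, put $u_Q(a,b)=\mathrm{Res}_{z=a}(Q\,q^j\,dz)$. The map $Q\mapsto u_Q$ is $G$-equivariant. The residue theorem gives $u_Q(b,a)=(-1)^{j+1}u_Q(a,b)$.

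Let $f\in\mathcal F_1$ have weight $2j$. Using the invariant pairing on $V_j$, let $c_f(e)\in V_j$ correspond to the linear form $Q\mapsto\iota_f(1_{I_e}\otimes Q)(1)$. Then $c_f(\bar e)=-c_f(e)$. Put
$$\varphi_f(a,b,e)=u_{c_f(e)}(a,b). \tag{3.4}$$
This function is a nonzero multiple of $\iota_f(1_{\mathbb Z_p}\otimes z^{j-1})$, and $\varphi_f\circ w=(-1)^j\varphi_f$.

**Proposition 3.1.** *If $j\ge s+s'$ and $P_{g,h}(\varphi_f)\ne0$, then $L(\frac12,f\otimes g\otimes h)\ne0$.*

*Proof.* Write $\doteq$ for equality up to a nonzero constant. Put $R=j+s+s'-2$. Since $q=-1/\big((z-a)((z-a)y-1)\big)$, we have
$$\Delta q^j\doteq\frac{(a-b)^R}{(z-a)^{j-d}(z-b)^{j+d}}=\sum_{i=0}^R(-1)^i\binom Ri(z-a)^{i+d-j}(z-b)^{2s'-2-i}.$$
Each term is a locally analytic section on all of $\mathbb P^1(\mathbb Q_p)^2$. The terms with $i\le2s'-2$ are killed by $\mu_h$, and those with $i\ge j-d$ are killed by $\mu_g$. By (3.1), the remaining terms give
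$$F(z):=(\mu_g\otimes\mu_h)(\Delta q^j)\doteq\sum_{r+r'=j-s-s'}\frac{(-1)^{r}\,g^{(r)}(z)\,h^{(r')}(z)}{r!\,r'!\,(2s-1+r)!\,(2s'-1+r')!}. \tag{3.5}$$
This is the Rankin–Cohen bracket of $g$ and $h$ of weight $2j$.

The residue of $Q\,q^jdz$ on the annulus of $e$ is $(1_{I_e}(a)-1_{I_e}(b))\,u_Q(a,b)$. Taking this residue commutes with $\Delta$ and with $\mu_g\otimes\mu_h$. Therefore
$$\sum_{e\bmod\Gamma'}\mathrm{Res}_e\big(c_f(e)\,F\,dz\big)=2P_{g,h}(\varphi_f). \tag{3.6}$$
The Hecke operators are self-adjoint for the pairing on the left. So $F$ has a nonzero component with the Hecke eigenvalues of $f$.

Let $B'$ be the indefinite quaternion algebra of discriminant $D$. The Čerednik–Drinfeld theorem [BC] identifies our rigid analytic forms, Hecke equivariantly, with holomorphic forms on the Shimura curves of $B'$. The bracket (3.5) depends only on the projective structure of the curve.

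The projective structures given by the complex and the $p$-adic uniformizations coincide. Indeed, both are invariant under $B'^\times(\mathbb A_f^p)$ on the tower of curves with maximal level at $p$. Their difference is therefore a quadratic differential on the complex upper half plane which is invariant under a dense subgroup of $SL_2(\mathbb R)$, and so it is zero.

Thus the complex bracket of $g$ and $h$ has nonzero Petersson product with $f$. The bracket is unchanged when derivatives are replaced by Maass raising operators. Hence some period (0.1) is nonzero, and [HK2] applies. ∎

The next lemma is an analogue of Katok's theorem on closed geodesics [Ka].

**Lemma 3.2.** *For every $f\in\mathcal F_1$ there is an $n\in\mathcal N$ with $n(\varphi_f)\ne0$.*

*Proof.* Otherwise, Lemma 2.2 gives $\varphi_f=\lambda\psi-\psi$ with $\psi$ locally analytic on $Y$. Let $X$ be either root vector for $A$. Since $X^j\varphi_f=0$, we have $X^j\psi=p^{\pm j}\lambda X^j\psi$. But $\lambda$ preserves the sup norm, so $X^j\psi=0$. Hence $\psi$ generates a finite-dimensional $\mathfrak{sl}_2$-module, and is locally algebraic.

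The locally algebraic functions on $\Gamma'\backslash G$ form a semisimple representation of $G$. Projecting to the image of $\iota_f$, we find that $1_{\mathbb Z_p}\in(\lambda-1)\mathrm{St}$. This is false, because the Hecke integral is an $A$-invariant linear form on $\mathrm{St}$ which is nonzero on the new vector. ∎

We now show that the vanishing of either half of $P_{g,h}$ forces much more to vanish.

**Proposition 3.3.** *Let $t\in\mathbb T_1$. Suppose that, for one sign $\epsilon$, the form $P^\epsilon_{g,h}\circ t$ vanishes on the locally algebraic vectors of $\mathcal C_1^{A_0}$. Then $t(\Pi_g\cdot\Pi_h)=0$.*

*Proof.* Let $u$ be a compactly supported locally algebraic function on $G/A$ with $u\circ w=\epsilon u$. Define $\iota(u)\in\mathcal C_1$ by $\iota(u)(x)=\mu(xu)$. Choose a compactly supported locally algebraic function $\tilde u$ on $G/A_0$ whose sum along the orbits of $\lambda$ is $u$, and put
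$$\Phi(x,y)=\sum_{\gamma\in\Gamma}\chi_1(\gamma)\,\tilde u(x^{-1}\gamma y).$$
This kernel is a finite sum of products of locally algebraic vectors. Each $T_\ell$, and hence $t$, acts on it in the same way in the two variables. Unfolding gives $P^\epsilon_{g,h}(\Phi(x,\cdot))=2[\Gamma:\Gamma']\,\iota(u)(x)$. The hypothesis therefore implies that $t\,\iota(u)=0$.

Let $J=s+s'-1$, so that $V_J\subset V_s\otimes V_{s'}$ is spanned by the translates of $1\otimes1$. For $Q=1\in V_J$ we have $u_Q\doteq y^{J-1}$, and so $\Delta u_Q\doteq da^{1-s}db^{1-s'}$. Take
$$u=u_Q\cdot(\sigma\otimes\sigma'\pm\sigma'\otimes\sigma),$$
where $\sigma$ and $\sigma'$ are locally constant with disjoint supports, and the sign is chosen so that $u\circ w=\epsilon u$. We obtain
$$t\big(\iota_g(\sigma\otimes1)\,\iota_h(\sigma'\otimes1)\big)=\mp\,t\big(\iota_g(\sigma'\otimes1)\,\iota_h(\sigma\otimes1)\big). \tag{3.7}$$
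Since constants are zero in $\mathrm{St}$, tensors with disjoint supports span $\mathrm{St}\otimes\mathrm{St}$. So (3.7) holds for all $\sigma$ and $\sigma'$. By equivariance, it also holds with $1\otimes1$ replaced by any element of $V_J$.

Fix $\sigma'$ and a continuous linear form $\nu$ on $\mathcal C_1$. Define linear forms on $\Pi_g\otimes V_{s'}$ and on $V_s\otimes\Pi_h$ by
$$\alpha(\varphi\otimes Q')=\nu\big(t(\varphi\cdot\iota_h(\sigma'\otimes Q'))\big),\qquad \beta(Q\otimes\psi)=\mp\nu\big(t(\iota_g(\sigma'\otimes Q)\cdot\psi)\big).$$
The representation $\mathrm{St}\otimes V_J$ embeds in both spaces, and $\alpha$ and $\beta$ agree on it. We claim that $\beta=0$ for any pair of continuous linear forms with this property. The proposition follows from the claim, since the image of $\iota_g$ is dense in $\Pi_g$.

By irreducibility under the Borel subgroup, $\iota_h(\mathrm{St}\otimes1)$ is dense in $\Pi_h$. The closure of $\mathrm{St}\otimes V_J$ in $V_s\otimes\Pi_h$ thus contains $1\otimes\Pi_h$. It is $G$-stable, so it is the whole space. Hence $\alpha$ determines $\beta$.

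The pairs $(\alpha,\beta)$ form a $G$-stable, finitely generated $\mathcal O[[K]][1/p]$-module. Its image under the first projection is a submodule of a finitely generated module, and so is closed. The open mapping theorem gives $\|\beta\|\le C\|\alpha\|$, with $C$ independent of the pair.

Suppose that $\beta\neq0$. After translating by $G$, we may assume that $\beta$ has a nonzero component along the weight vector of $V_s^*$ which $\lambda$ expands most. As $\Pi_g$ and $\Pi_h$ are unitary, we get
$$\|\lambda^n\beta\|\gg p^{n(s-1)},\qquad \|\lambda^n\alpha\|\ll p^{n(s'-1)}.$$
Since $s>s'$, this is a contradiction. ∎

## §4. Products of $p$-adic automorphic forms

The following theorem says that no three components of the Hecke algebras are orthogonal for multiplication. Its proof, which uses different methods, is given in the Appendix.

**Theorem 4.1.** *For $i=1,2,3$, let $t_i\in\mathbb T_i$ be a nonzero element such that $t_i\mathcal C_i$ is new. Then*
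$$t_1\big(t_2\mathcal C_2\cdot t_3\mathcal C_3\big)\ne0. \tag{4.1}$$

**Corollary 4.2.** *Let $Z$ be an essential component of $\mathrm{Spec}\,\mathbb T_1$, and let $t$ be a nonzero multiple of $t_Z$. Then, for almost all $h$, we have $t(\Pi_g\cdot\Pi_h)\ne0$ for almost all $g$.*

*Proof.* Suppose that, for a given $h$, the set of $g$ with $t(\Pi_g\cdot\Pi_h)=0$ is not sparse. By Lemma 1.3 it is dense in an essential component $Z_2$. By Lemma 1.4, $t(t_{Z_2}\mathcal C_2\cdot\Pi_h)=0$.

If the set of such $h$ is not sparse, then a single $Z_2$ occurs for a set of $h$ which is not sparse. The same two lemmas give an essential component $Z_3$ with $t(t_{Z_2}\mathcal C_2\cdot t_{Z_3}\mathcal C_3)=0$. This contradicts Theorem 4.1. ∎

## §5. Proof of the theorem

We apply §2 to $\mathcal C_1$. Let $Z$ be an essential component, and suppose that $\mathcal N^\epsilon$ has rank at most $1$ on $Z$. For a pair with $k_g>k_h$, let $\Theta^\epsilon_{g,h}$ be the function attached to $P^\epsilon_{g,h}$ by Proposition 2.5. Then
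$$\Theta^\epsilon_{g,h}=0\quad\Longrightarrow\quad \tau^\epsilon t_Z(\Pi_g\cdot\Pi_h)=0. \tag{5.1}$$
To see this, write a locally algebraic vector as a sum of eigenvectors. Those whose point is not on $Z$ are killed by $t_Z$. The others are killed by $P^\epsilon_{g,h}\circ\tau^\epsilon$, by (2.7). So Proposition 3.3 applies.

If $\mathcal N^\epsilon$ had rank $0$ on $Z$, the conclusion of (5.1) would hold for every pair with $k_g>k_h$, contrary to Corollary 4.2. Thus both ranks are positive. By Proposition 2.1, their sum is at most $2$. Hence
$$\mathrm{rank}_Z\,\mathcal N^+=\mathrm{rank}_Z\,\mathcal N^-=1, \tag{5.2}$$
and both functions $\Theta^\pm_{g,h}$ are defined.

There are only finitely many pairs $(Z,\epsilon)$. By (5.1) and Corollary 4.2, for almost all $h$ and then for almost all $g$, both functions $\Theta^\pm_{g,h}$ are nonzero on every essential component. Fix such a pair $(g,h)$.

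By Lemma 1.3, almost every $f\in\mathcal F_1$ has weight $2j\ge k_g+k_h$, lies on an essential component $Z$, and satisfies
$$\tau^\epsilon(x_f)\,\Theta^\epsilon_{g,h}(x_f)\ne0,\qquad\epsilon=(-1)^j.$$
Consider such an $f$. Since $\varphi_f\circ w=\epsilon\varphi_f$, Lemma 3.2 gives an element of $\mathcal N^\epsilon$ which is nonzero on $\varphi_f$. By (2.6), it follows that $n^\epsilon(\varphi_f)\ne0$. Now (2.7) gives
$$2\,\tau^\epsilon(x_f)\,P_{g,h}(\varphi_f)=\Theta^\epsilon_{g,h}(x_f)\,n^\epsilon(\varphi_f)\ne0. \tag{5.3}$$
By Proposition 3.1, $L(\frac12,f\otimes g\otimes h)\ne0$. The theorem is proved.

For the corollary, recall that the vanishing of the central value is preserved by $\mathrm{Aut}(\mathbb C)$ when $k_f\ge k_g+k_h$ [HK1]. The exceptional set of $h$ is therefore stable under $\mathrm{Aut}(\mathbb C)$. The exceptional set of $g$ is stable under the automorphisms fixing $h$. The exceptional set of $f$ of weight at least $k_g+k_h$ is stable under those fixing $g$ and $h$. Conjugation preserves weights, so in each case the orbits have bounded size. This bounds the degrees of the Hecke fields.

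**Remark 5.1.** The proof shows that, for the pairs $(g,h)$ above, the Rankin–Cohen brackets of $g$ and $h$ have nonzero projection to all but boundedly many $f\in\mathcal F_1$ in each weight. L-functions enter only through the last step of Proposition 3.1. The hypothesis $D>1$ is used to supply the prime $p$.

## Appendix: Proof of Theorem 4.1

Suppose that the left side of (4.1) is zero. We pass to complex coefficients and let the level at $p$ grow. The plan is to show that the limiting kernels of three spectral projectors are purely local, and then to contradict a local positivity statement.

Put $H=\mathbf G(\mathbb A_f^p)$, with $\mathrm{vol}(U)=1$. Put $K_0=PGL_2(\mathbb Z_p)$ and $\Sigma=\mathbf G(\mathbb Q)\cap K_0$. Then $\Sigma$ is a cocompact lattice in $H$, and
$$\mathbf G(\mathbb Q)\backslash\mathbf G(\mathbb A_f)=\Sigma\backslash(K_0\times H).$$
Let $K_n$ be the $n$-th congruence subgroup of $K_0$. Put $Q_n=K_0/K_n$, with counting measure, and $X_n=\Sigma\backslash(Q_n\times H)$.

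The space $W_{i,n}=t_i\mathcal C_i^{K_n}\otimes\mathbb C$ is a sum of Hecke eigenspaces in $\mathcal C_i^{K_n}\otimes\mathbb C\subset L^2(X_n)$. Since $t_1$ is self-adjoint for the bilinear pairing, our assumption gives $\int_{X_n}\varphi_1\varphi_2\varphi_3=0$ for all $\varphi_i\in W_{i,n}$.

The orthogonal projector onto $W_{i,n}$ commutes with $Q_n$. Its kernel at $((q,u),(q',v))$ can therefore be written $k_{i,n}(qq'^{-1};u,v)$, and
$$k_{i,n}(\gamma q\gamma'^{-1};\gamma u,\gamma'v)=k_{i,n}(q;u,v)\qquad(\gamma,\gamma'\in\Sigma).$$
Because it is a projector, $\sum_q|k_{i,n}(q;u,v)|^2$ is bounded independently of $n$, $u$ and $v$. Expanding the kernels in orthonormal bases, we see that $k_{1,n}k_{2,n}k_{3,n}$ has integral zero over $\Sigma^2\backslash(Q_n\times H^2)$.

Fix a nonprincipal ultrafilter on $\mathbb N$. Let $\mathcal R$ be the ultraproduct of the rings $\mathbb Z/p^n$, so that $\mathcal Q=PGL_2(\mathcal R)$ is the ultraproduct of the $Q_n$. The limits $k_i$ of the $k_{i,n}$ are square integrable on $\mathcal Y=\Sigma^2\backslash(\mathcal Q\times H^2)$, where $\mathcal Q$ has counting measure. Moreover
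$$\int_{\mathcal Y}k_1k_2k_3=0. \tag{A.1}$$
Indeed, $u$ and $v$ may be restricted to a finite set. For each $\delta>0$, only boundedly many $q$ have $|k_{1,n}|>\delta$. By the Cauchy–Schwarz inequality, the other $q$ contribute $O(\delta)$.

Let $\mathfrak a$ be the kernel of $\mathcal Q\to PGL_2(\mathcal R[1/p])$. Its elements are represented by sequences in $K_{n-c}/K_n$ with $c$ fixed. Thus $\mathfrak a\simeq(\mathbb Q_p/\mathbb Z_p)^3$, and $K_0$ acts on $\mathfrak a$ by conjugation.

**Lemma A.1.** *Let $q\in\mathcal Q$ with $q\notin\Sigma\mathfrak a$. Then $\Sigma\cap q^{-1}\Sigma q$ has a subgroup of index at most $4$ which is contained in $F^\times/\mathbb Q^\times$ for some subfield $F$ of $B$.*

*Proof.* Regard $B$ as a subring of $M_2(\mathcal R[1/p])$. Let $F$ be the subalgebra of those $b\in B$ for which $qbq^{-1}\in B$.

If $F=B$, the Skolem–Noether theorem shows that $q$ agrees over $\mathcal R[1/p]$ with an element of $\mathbf G(\mathbb Q)$. This element is integral at $p$ because $q$ is, so $q\in\Sigma\mathfrak a$. Hence $F\ne B$, and $F$ is a field.

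Let $b\in B^\times$ represent an element of $\Sigma\cap q^{-1}\Sigma q$. Then $qbq^{-1}=zb'$, with $b'\in B^\times$ and $z$ a scalar. If $\mathrm{tr}\,b\ne0$, taking traces shows that $z\in\mathbb Q$, and so $b\in F$. Representatives of distinct cosets modulo $F^\times$ are therefore orthogonal for the norm form. There are at most four of them. ∎

**Lemma A.2.** *Each $k=k_i$ vanishes unless $q\in\Sigma\mathfrak a$. For $\alpha\in\mathfrak a$, we have $k(\alpha;u,v)=\kappa(\alpha,v^{-1}u)$, where $\kappa=\kappa_i$ is invariant under conjugation of $\alpha$ by $K_0$.*

*Proof.* For $\ell\nmid N$, the operator $T_\ell$ acts on $k$ in the same way in $u$ and in $v$. Apply it once more in $u$, and write $\sim$ for adjacency in the tree at $\ell$. We get
$$(\ell+1)\,k(q;u,v)=\sum_{u'\sim u,\ v'\sim v}k(q;u',v')-\sum_{\mathrm{dist}(u'',u)=2}k(q;u'',v). \tag{A.2}$$
We let $\ell\to\infty$. Consider any sum of $O(\ell^2)$ values of $k$, at points which map to $\mathcal Y/U^2$ with bounded multiplicity. Such a sum is $o(\ell)$. This follows by removing a large finite subset of $\mathcal Y/U^2$ and applying the Cauchy–Schwarz inequality to the rest.

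The second sum in (A.2) is of this type. An equivalence $(\gamma,\gamma')$ between two of its points is determined by $\gamma'$, which lies in the finite stabilizer of $vU$.

Suppose that $q\notin\Sigma\mathfrak a$. The points of the first sum which are equivalent to $(q;u',v')$ come from elements of $\Sigma\cap q^{-1}\Sigma q$ taking $v'$ to a neighbour of $v$. Two such elements in the same coset modulo $F^\times$ differ by some $z\in F^\times/\mathbb Q^\times$. This $z$ lies in a compact subgroup at every prime other than $\ell$, and it moves $v'$ a distance at most $2$. Hence $z/\bar z$ is a unit away from $\ell$ and has valuations of absolute value at most $2$ above $\ell$. Since $F$ is $\mathbb Q$ or imaginary quadratic, the number of such $z$ is bounded. So the first sum is also $o(\ell)$, and $k(q;u,v)=0$.

Now let $q=\alpha\in\mathfrak a$. Then $\gamma\alpha=\alpha\gamma'$ forces $\gamma=\gamma'$. For large $\ell$, the elements $u$ and $v$ define the same vertex of the tree at $\ell$. If $u'$ and $v'$ define different vertices, this vertex is their midpoint. Any equivalence between two such terms therefore fixes $vU$, and these terms contribute $o(\ell)$.

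To interpret the remaining $\ell+1$ terms, fix $x\in H$ and put
$$\Phi(z,v)=k(z\alpha z^{-1};vx,v).$$
This is a smooth function on $\Sigma\backslash(K_0\times H)$. We have shown that $\Phi=\lim_\ell(\ell+1)^{-1}T_\ell\Phi$. The eigenvalues of $T_\ell$ on an infinite-dimensional automorphic representation are $o(\ell)$. On a nontrivial character they equal $-(\ell+1)$ for infinitely many $\ell$. Hence $\Phi$ is constant. ∎

By Lemma A.2, (A.1) becomes
$$\int_{\mathfrak a\times H}\kappa_1\kappa_2\kappa_3=0. \tag{A.3}$$
Convolution with $\kappa_i$ is an operator between $0$ and $1$. This is because any finite subset of $\mathfrak a\times H/U$ injects into $X_n/U$ for large $n$, so that the corresponding matrix is a limit of compressions of projectors.

We can remove the primes dividing $N/p$ from (A.3). For $\ell\mid D/p$, we have $U_\ell=\mathbf G(\mathbb Q_\ell)$, and $\chi_1\chi_2\chi_3=1$. For $\ell\mid N/D$, newness shows that, in the variable at $\ell$, the function $\kappa_i$ is a multiple of the matrix coefficient of the Steinberg new vector. That coefficient has absolute value $\ell^{-m}$ on the $2\ell^m$ edges at distance $m\geq1$. The local factor in (A.3) is therefore at least $1-2/(\ell^2-1)>0$.

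At the remaining places we apply the Fourier and Satake transforms. Let $\Xi_p$ be the Pontryagin dual of $\mathfrak a$. For $\ell\nmid N$, let $\Xi_\ell$ be the tempered spherical dual at $\ell$. Let $\nu=\prod\nu_\ell$ be the product of the Plancherel probability measures on $\Xi=\Xi_p\times\prod_{\ell\nmid N}\Xi_\ell$. The transform of $\kappa_i$ is a measurable function $a_i:\Xi\to[0,1]$.

**Lemma A.3.** *For almost every $\xi\in\Xi_p$, the set $E_i=\{a_i>0\}$ has positive measure in the fibre over $\xi$.*

*Proof.* We have $\kappa_i(\alpha,1)=\lim\mathrm{tr}(\alpha\mid W_{i,n})/\mathrm{vol}(X_n)$. Fix a character of $\mathfrak a[p^c]=K_{n-c}/K_n$. The integral of $a_i$ over the part of $\Xi$ lying above this character is then the limit of the dimension of the corresponding isotypic subspace of $W_{i,n}$, divided by $\mathrm{vol}(X_n)\asymp p^{3n}$.

Choose a nonzero entry of the matrix of $t_i$ over the domain $\mathcal O[[K]]$. By Harris's theorem on torsion Iwasawa modules [Ha], its kernel on functions on $K/K_n$ has dimension $O(p^{2n})$. The isotypic subspace therefore has dimension at least $[K:K_{n-c}]-O(p^{2n})$.

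So the integral is at least $\delta p^{-3c}$, with $\delta>0$ independent of $c$ and of the character. It follows that the integral of $a_i$ over almost every fibre is at least $\delta$. ∎

Let $\nu_p^{(3)}$ be the Haar probability measure on the subgroup $\xi_1\xi_2\xi_3=1$ of $\Xi_p^3$. For $\ell\nmid N$, let $\nu_\ell^{(3)}=\mathcal I_\ell\cdot\nu_\ell^3$, where $\mathcal I_\ell$ is the integral over $PGL_2(\mathbb Q_\ell)$ of the product of the three spherical functions. By the unramified computation in [Ic],
$$\mathcal I_\ell=\frac{\zeta_\ell(2)^2\,L(\frac12,\pi_1\otimes\pi_2\otimes\pi_3)}{\prod_iL(1,\pi_i,\mathrm{Ad})}>0. \tag{A.4}$$
By Plancherel inversion, $\nu_\ell^{(3)}$ is a probability measure whose three marginals are $\nu_\ell$. Let $\nu^{(3)}$ be the product of all these measures.

The integral of $\kappa_1\kappa_2\kappa_3$ over the remaining variables equals $\int a_1a_2a_3\,d\nu^{(3)}$. This identity is immediate for compactly supported $\kappa_i$. It extends to the general case because both sides are continuous under uniformly bounded $L^2$ convergence of the $a_i$. Hence (A.3) gives
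$$\nu^{(3)}(E_1\times E_2\times E_3)=0. \tag{A.5}$$

We show that this is impossible. Let $S$ be a finite set consisting of $p$ and of primes not dividing $N$. Let $E_i^S\subset\prod_{\ell\in S}\Xi_\ell$ be the set of points over which the fibre of $E_i$ has measure greater than $2/3$. By the martingale convergence theorem, the inverse image of $E_i^S$ in $\Xi$ converges in measure to $E_i$ as $S$ grows.

By Lemma A.3, we can therefore choose $S$ so that, for each $i$, the set of $\xi\in\Xi_p$ over which $E_i^S$ has positive measure has itself measure greater than $2/3$. Three events of probability greater than $2/3$ meet with positive probability. So the product of these three subsets of $\Xi_p$ has positive $\nu_p^{(3)}$-measure. By (A.4), the set $E_1^S\times E_2^S\times E_3^S$ has positive measure for $\prod_{\ell\in S}\nu_\ell^{(3)}$.

Over each point of this set, the three fibres of the $E_i$ again have measure greater than $2/3$. Their product thus has positive measure for $\prod_{\ell\notin S}\nu_\ell^{(3)}$. This contradicts (A.5) and proves Theorem 4.1. ∎

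## References

[AZ] N. Anantharaman and S. Zelditch, Patterson–Sullivan distributions and quantum ergodicity, Ann. Henri Poincaré 8 (2007).

[BC] J.-F. Boutot and H. Carayol, Uniformisation $p$-adique des courbes de Shimura, Astérisque 196–197 (1991).

[BKNO] A. Burungale, S. Kobayashi, K. Nakamura and K. Ota, A local sign decomposition for symplectic self-dual Galois representations of rank two, arXiv:2508.17776.

[Co] P. Colmez, Représentations de $GL_2(\mathbb Q_p)$ et $(\varphi,\Gamma)$-modules, Astérisque 330 (2010).

[CD] P. Colmez and G. Dospinescu, Complétés universels de représentations de $GL_2(\mathbb Q_p)$, Algebra Number Theory 8 (2014).

[Cn] B. Conrad, Irreducible components of rigid spaces, Ann. Inst. Fourier 49 (1999).

[FW] B. Feigon and D. Whitehouse, Exact averages of central values of triple product L-functions, arXiv:1005.0646.

[Gu] B. Guan, Averages and nonvanishing of central values of triple product L-functions, arXiv:2101.12400.

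[Ha] M. Harris, $p$-adic representations arising from descent on abelian varieties, Compositio Math. 39 (1979); correction, 121 (2000).

[HK1] M. Harris and S. Kudla, The central critical value of a triple product L-function, Ann. of Math. 133 (1991).

[HK2] M. Harris and S. Kudla, On a conjecture of Jacquet, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.

[Ic] A. Ichino, Trilinear forms and the central values of triple product L-functions, Duke Math. J. 145 (2008).

[IS] H. Iwaniec and P. Sarnak, The non-vanishing of central values of automorphic L-functions and Landau–Siegel zeros, Israel J. Math. 120 (2000).

[Ka] S. Katok, Closed geodesics, periods and arithmetic of modular forms, Invent. Math. 80 (1985).

[Li] R. Liu, Cohomology and duality for $(\varphi,\Gamma)$-modules over the Robba ring, Int. Math. Res. Not. (2008).

[Lv] A. N. Livšic, Cohomology of dynamical systems, Math. USSR Izv. 6 (1972).

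[Lo] D. Loeffler, $p$-adic L-functions in universal deformation families, Ann. Math. Québec 47 (2023).

[NT] J. Newton and J. Thorne, Adjoint Selmer groups of automorphic Galois representations of unitary type, J. Eur. Math. Soc. 25 (2023).

[Pan] L. Pan, The Fontaine–Mazur conjecture in the residually reducible case, J. Amer. Math. Soc. 35 (2022).

[Pa] V. Paškūnas, The image of Colmez's Montreal functor, Publ. Math. IHÉS 118 (2013).

[PT] V. Paškūnas and S.-N. Tung, Finiteness properties of the category of mod $p$ representations of $GL_2(\mathbb Q_p)$, Forum Math. Sigma 9 (2021).

[Pr] D. Prasad, Trilinear forms for representations of $GL(2)$ and local $\epsilon$-factors, Compositio Math. 75 (1990).

[Se] S. Sen, The analytic variation of $p$-adic Hodge structure, Ann. of Math. 127 (1988).

[Te] J. Teitelbaum, Values of $p$-adic L-functions and a $p$-adic Poisson kernel, Invent. Math. 101 (1990).
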